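# Tight inclusions without groups: maximal subalgebras of purely infinite simple C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suzuki constructed rigid C\*-inclusions without intermediate C\*-algebras by perturbing actions of the free group $\mathbb F_\infty$. We show that no group is needed. Every proper unital inclusion of an infinite-dimensional simple C\*-algebra $B$ in a separable purely infinite simple C\*-algebra $A$ is asymptotically unitarily equivalent to a proper inclusion that has no intermediate closed subalgebras and satisfies $B\subset A\subset I(B)$. A non-unital version also holds. This proves Ozawa's conjecture on injective envelopes for all separable simple exact C\*-algebras. We also extend Suzuki's crossed product theorem to all non-abelian free groups and remove both of its hypotheses on the actions.

## 1. Introduction

Write $\tilde A$ for $A$ if $A$ is unital, and for its unitization otherwise. Write $I(A)$ for Hamana's injective envelope of $\tilde A$ [Ham]. A C\*-algebra is *elementary* if it is isomorphic to the compact operators on some Hilbert space. We call an inclusion $B\subset A$ of C\*-algebras

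* *nondegenerate* if $B$ contains an approximate unit for $A$, so that $\tilde B\subset\tilde A$ unitally;
* *strongly maximal* if $B\ne A$ and no closed subalgebra, **self-adjoint or not**, lies strictly between $B$ and $A$;
* *rigid* if $\mathrm{id}_A$ is the only completely positive map $A\to A$ fixing $B$ pointwise;
* *essential* if it is nondegenerate and $\tilde B\subset I(B)$ extends to an injective \*-homomorphism $\tilde A\to I(B)$.

Essential inclusions are rigid. Indeed, a completely positive map $A\to A$ fixing $B$ is contractive, so it extends to a unital completely positive (ucp) map on $I(B)$. By Hamana's rigidity theorem this extension is the identity.

### Previous results

**Theorem (Suzuki [S1, Main Theorem]).** *Let $\alpha$ be an approximately inner action of $\mathbb F_\infty$ on a unital separable purely infinite simple C\*-algebra $A$. There is an inner perturbation $\gamma$ of $\alpha$ such that, for every action $\beta$ on a simple C\*-algebra $B$ with $B^\beta\neq0$, the inclusion $B\rtimes_{r,\beta}\mathbb F_\infty\subset(A\otimes B)\rtimes_{r,\gamma\otimes\beta}\mathbb F_\infty$ is rigid and has no intermediate C\*-algebras.*

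Here *inner perturbation* means that every $\gamma_g\alpha_g^{-1}$ is inner. Suzuki deduced that, for separable nuclear $B$, these crossed products embed into Kirchberg algebras rigidly, KK-equivalently and without intermediate C\*-algebras. The first minimal nuclear ambient algebras, also built from free group actions, appeared in [S2].

Other descriptions of intermediate algebras, such as [S3, Am, AJ], rely on a crossed product or tensor product structure. Galois correspondences produce maximal C\*-subalgebras such as $B\subset B\rtimes\mathbb Z/p$ (see [R2]), but these have conditional expectations and so are not rigid.

Ozawa [O] conjectured that every separable exact $B$ admits a nuclear C\*-algebra $N$ with $B\subset N\subset I(B)$, and proved this for reduced free group C\*-algebras. Kalantar and Kennedy [KK] proved it for the reduced C\*-algebras of all exact groups. Buss, Echterhoff and Willett [BEW, Cor. 8.4] proved it for reduced crossed products of commutative C\*-algebras by exact groups. Hasegawa [Has] found rigid nuclear embeddings of many reduced free products. To my knowledge, neither rigid nor minimal nuclear embeddings were known to exist for general simple exact C\*-algebras.

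### New results

**Theorem A.** *Let $A$ be a separable purely infinite simple C\*-algebra. Let $B\subsetneq A$ be a nondegenerate inclusion with $B$ simple and non-elementary. There is a norm-continuous path $(u_\tau)_{\tau\ge0}$ of unitaries in $\tilde A$, with $u_0=1$, such that*
$$\iota(b)=\lim_{\tau\to\infty}u_\tau bu_\tau^*$$
*exists for all $b\in B$, and $\iota(B)\subset A$ is strongly maximal and essential, hence rigid.*

*Conversely, every nonzero strongly maximal C\*-subalgebra of $A$ is simple, non-elementary and nondegenerate.*

No nuclearity or regularity is assumed of $B$. The map $\iota$ is homotopic to the given inclusion, so it has the same KK-class.

**Corollary B.** *Let $B$ be a separable simple non-elementary C\*-algebra.*

1. *If $B$ is exact, it has a strongly maximal essential embedding into $\mathcal O_2$ when it is unital, and into $\mathcal O_2\otimes\mathbb K$ otherwise. In the unital case $I(B)\cong I(\mathcal O_2)$.*
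2. *$B$ has a strongly maximal essential embedding into a Kirchberg algebra that is also a KK-equivalence if and only if $B$ is exact and KK-equivalent to a separable nuclear C\*-algebra.*

Elementary algebras are nuclear, so **Ozawa's conjecture holds for every separable simple exact C\*-algebra**. Each such algebra also has a minimal nuclear ambient algebra. This includes $C_r^*(\Gamma)$ for every countable exact C\*-simple group $\Gamma$. We do not address the non-simple case of the conjecture.

Theorem A perturbs the embedding. The next theorem perturbs only the action, and contains Suzuki's Main Theorem as a special case.

**Theorem C.** *Let $\Gamma=\mathbb F_n$ with $2\le n\le\infty$, and let $\alpha$ be any action of $\Gamma$ on a unital separable purely infinite simple C\*-algebra $A$. There is an inner perturbation $\gamma$ of $\alpha$ such that, for every action $\beta$ of $\Gamma$ on any simple C\*-algebra $B$, the inclusion*
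$$\mathcal C=B\rtimes_{r,\beta}\Gamma\ \subset\ \mathcal D=(A\otimes B)\rtimes_{r,\gamma\otimes\beta}\Gamma$$
*has the following properties.*

1. *Every closed $\mathcal C$-sub-bimodule of $\mathcal D$ is contained in $\mathcal C$ or equals $\mathcal D$.*
2. *Every bounded $\mathcal C$-bimodule map $\mathcal D\to\mathcal D$ is a scalar multiple of the identity.*

*In particular, $\mathcal C\subset\mathcal D$ is strongly maximal and rigid.*

Theorem C fails for $n=1$, since an invariant state on $A$ gives a conditional expectation onto $\mathcal C$.

Inclusions of the form $\mathcal C\subset\mathcal D$, including Suzuki's, are never essential. An equivariant ucp map $A\to\ell^\infty(\Gamma)$ induces a completely positive contraction on $\mathcal D$ that is a faithful \*-homomorphism on $\mathcal C$ but is not completely isometric. So the inclusions of Theorem A are tighter than any inclusion of this form.

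### Sources of the methods

Moving vectors by almost central unitaries is an idea from Kishimoto, Ozawa and Sakai [KOS]. We combine it with excision [AAP] and Voiculescu's theorem. The main new step is a further almost central rotation, after which a prescribed element of $A$ can be approximately recovered from $B$ and a given element outside $B$, with a universal Lipschitz constant. Theorem C uses excision and Powers averaging [Po], as [S1] does, together with Berg's gradual interchange technique [Be].

## 2. Preliminaries

We use the following standard facts. Representations are nonzero and nondegenerate, and are extended unitally to unitizations. Inner products are linear in the first variable.

**(F1)** (Voiculescu; see [BO, §1.7].) Any two representations of a separable simple non-elementary C\*-algebra on separable Hilbert spaces are approximately unitarily equivalent.

**(F2)** (Quasicentral approximate units.) Given finitely many operators and vectors in a Hilbert space, there is a finite-rank positive contraction that fixes the vectors and has arbitrarily small commutators with the operators.

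**(F3)** (Glimm; see [Pe, §6.8].) A separable simple non-elementary C\*-algebra has uncountably many inequivalent irreducible representations. Hence no representation on a separable Hilbert space contains them all.

**(F4)** (Glimm.) Let $D_0$ be a nonzero hereditary subalgebra of a simple non-elementary C\*-algebra, and let $N\ge1$. There are contractions $c_1,\dots,c_N\in D_0$ and a positive norm-one $g\in D_0$ with $c_k^*c_l=0$ for $k\neq l$ and $c_k^*c_kg=g$. These come from a nonzero \*-homomorphism $C_0(0,1]\otimes M_N\to D_0$ [KR, Prop. 4.10].

**(F5)** Let $D$ be simple, let $a,b\in D_+$ with $\|a\|=1\ge\|b\|$, and let $\varepsilon>0$. There are $x_1,\dots,x_N\in D$ with $\sum x_k^*x_k\le1$ and $\|\sum x_k^*ax_k-b\|<\varepsilon$ [S1, Lemma A.2]. If $D$ is purely infinite, one can take $N=1$ [R1, §4.1].

For an inclusion $B\subset A$, a *$B$-contraction* is a map $\Lambda:A\to A$ given by a finite sum
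$$\Lambda(a)=\sum_k b_k^*ac_k,\qquad b_k,c_k\in B,\qquad \sum b_k^*b_k\le1,\quad\sum c_k^*c_k\le1.$$
Such maps are contractive, preserve every $B$-sub-bimodule, and are closed under composition.

Until the end of Section 3, $B\subset A$ is as in the hypothesis of Theorem A. The first lemma stores an arbitrary element of $A$ in an arbitrarily small hereditary subalgebra.

**Lemma 2.1.** *Let $0\ne d\in B_+$, let $y\in A$ be a contraction, and let $\varepsilon>0$. There are a self-adjoint contraction $h\in\overline{dAd}$ and $B$-contractions $\Lambda_1,\Lambda_2,\Lambda_3$ with*
$$\|\Lambda_1(h)\Lambda_2(h)\Lambda_3(h)-y\|<\varepsilon.$$

*Proof.* By nondegeneracy, choose a positive contraction $b\in B$ with $\|byb-y\|<\varepsilon/2$. Apply (F4) in $\overline{dBd}$ to get $c_1,\dots,c_4$ and $g$. By (F5), choose $x_1,\dots,x_N\in B$ with
$$\sum x_k^*x_k\le1,\qquad\Big\|\sum x_k^*g^2x_k-b\Big\|<\varepsilon/8.$$
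Apply (F4) in $\overline{gBg}$ to get contractions $r_1,\dots,r_N$ and a positive norm-one $g'$.

The algebra $A_0=\overline{gAg}$ is purely infinite and simple. By (F5) there is a contraction $z_1\in g'A_0$ with $\|z_1^*z_1-g^2\|<\varepsilon/8$. Put
$$w=\sum_k r_kz_1x_k,\qquad z_2=wyw^*.$$
Then $w^*w=\sum x_k^*z_1^*z_1x_k$, so $\|w\|\le1$ and $\|w^*w-b\|<\varepsilon/4$. Also $z_2$ is a contraction in $A_0$. Define
$$h=c_1z_1c_2^*+c_2z_1^*c_1^*+c_3z_2c_4^*+c_4z_2^*c_3^*\in\overline{dAd}.$$
The row $(c_1,\dots,c_4)$ is a contraction, so $\|h\|\le1$. Moreover $c_1^*hc_2=z_1$ and $c_3^*hc_4=z_2$. The maps
$$\Lambda_3(a)=\sum_k r_kc_1^*ac_2x_k,\qquad\Lambda_2(a)=c_3^*ac_4,\qquad\Lambda_1(a)=\Lambda_3(a^*)^*$$
are $B$-contractions. Finally, $\Lambda_1(h)\Lambda_2(h)\Lambda_3(h)=w^*w\,y\,w^*w$ is within $\varepsilon$ of $y$. ∎

## 3. The local perturbation

Consider two conditions on a C\*-subalgebra $B'\subset A$. Here $a\in M_m(\tilde A)$, $\delta>0$ and $x,y\in A$.

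* **$\mathrm N(a,\delta)$.** There are contractive columns $b,c\in M_{m,1}(B')$ and $b_0\in B'$ with $\|b^*ac-b_0\|<\delta$ and $\|b_0\|>\|a\|-\delta$.
* **$\mathrm G(x,y)$.** There are $B'$-contractions $\Lambda_j$ and elements $b_j\in B'$, for $j=1,2,3$, such that $m_j=10\Lambda_j(x)+b_j$ satisfy $\|m_j\|<2$ and $\|m_1m_2m_3-y\|<1/2$.

Fix a finite set $F\subset B$, a functional $f\in A^*$ and $\varepsilon>0$. Call a unitary in $\tilde A$ *$\varepsilon$-small* if it is joined to $1$ by a continuous path of unitaries $u_\tau$, all of which satisfy
$$\|[u_\tau,b]\|<\varepsilon\quad(b\in F),\qquad\|f\circ\operatorname{Ad}u_\tau^*-f\|<\varepsilon.$$
A product of two $\varepsilon$-small unitaries is $2\varepsilon$-small. The functional $f$ will serve to keep the limiting embedding from being surjective.

**Proposition 3.1.**

1. *For all $a\in M_m(\tilde A)$ and $\delta>0$, there is an $\varepsilon$-small unitary $u$ such that $uBu^*$ satisfies $\mathrm N(a,\delta)$.*
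2. *If $\operatorname{dist}(x,B)>1$ and $\|y\|\le1$, there is a $2\varepsilon$-small unitary $V$ such that $VBV^*$ satisfies $\mathrm G(x,y)$.*

We work in the norm ultrapowers $B_\omega\subset A_\omega\subset(\tilde A)_\omega$ for a free ultrafilter $\omega$ on $\mathbb N$. A unitary in $(\tilde A)_\omega$ is called $\varepsilon$-small if it is represented by a sequence of $\varepsilon$-small unitaries.

### 3.1. Two pure states

Let $D$ be $A$ or $B$, and let $\theta$ be a pure state of $D$ with GNS triple $(\pi_\theta,H_\theta,\xi_\theta)$. Put $L=\{a\in\tilde D:\pi_\theta(a)\xi_\theta=0\}$. By Kadison transitivity, $H_\theta=\pi_\theta(D)\xi_\theta$, and the kernel of $\theta$ in $\tilde D$ is $L+L^*$ [Pe, §3.13]. By separability, $L=\overline{\tilde Dl_\theta}$ for some positive $l_\theta\in L$. We record three consequences.

**(a)** If a representation $\rho$ of $D$ does not contain $\pi_\theta$, then $\rho(l_\theta)$ has dense range. Indeed, a unit vector in its kernel would give a state vanishing on $L+L^*$, hence equal to $\theta$.

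**(b)** If $r\in A_\omega$ and $l_\theta r=0$, then $Lr=0$. Hence $r^*ar=\theta(a)r^*r$ for all $a\in\tilde D$.

**(c)** If $D$ is non-unital, the image of $l_\theta$ in $\tilde D/D=\mathbb C$ is nonzero, since $\ker\theta\ne D$. In that case we rescale so that this image is $2$. Let $\chi_n(s)=\min(1,\max(0,2-ns))$. Then, in all cases, the elements $\chi_n(l_\theta)$ are positive norm-one elements of $D$. We have $\chi_n\chi_{2n}=\chi_{2n}$ and $\|l_\theta\chi_n(l_\theta)\|\to0$.

Write $f$ as a matrix coefficient of a representation $\sigma$ of $A$ on a separable Hilbert space. By (F3), choose a pure state $\varphi$ of $A$ such that $\sigma$ does not contain $\pi_\varphi$. Then choose a pure state $\psi$ of $B$ such that $(\sigma\oplus\pi_\varphi)|_B$ does not contain $\pi_\psi$. Put
$$e_n=\chi_n(l_\psi),\qquad e=(e_n)_n\in B_\omega,\qquad d=(e_{2n})_n\in B_\omega.$$
Then $l_\psi e=0$, $ed=d$ and $\|d\|=1$.

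By (F5) there are contractions $x_n\in A$ with $\|x_n^*\chi_n(l_\varphi)^2x_n-e_n^2\|\to0$. The element $v=(\chi_n(l_\varphi)x_n)_n\in A_\omega$ satisfies $l_\varphi v=0$ and $v^*v=e^2$.

### 3.2. Transferring finite-rank operators to the ultrapower

Let $H=H_\psi\oplus H_\varphi$, with the representation $\pi=\pi_\psi\oplus\pi_\varphi|_B$ of $B$. By (b), there is a well-defined linear map
$$S:H\to A_\omega,\qquad S\big(\pi_\psi(b)\xi_\psi\oplus\pi_\varphi(a)\xi_\varphi\big)=be+av.$$
It satisfies $S(H_\psi)\subset B_\omega$ and
$$bS(\zeta)=S(\pi(b)\zeta),\qquad aS(\eta)=S(\pi_\varphi(a)\eta)\tag{1}$$
for $b\in\tilde B$, $\zeta\in H$, $a\in\tilde A$ and $\eta\in H_\varphi$. We claim that
$$S(\zeta)^*S(\zeta')=\langle\zeta',\zeta\rangle e^2\qquad(\zeta,\zeta'\in H).\tag{2}$$
On each summand this follows from (b), and in particular $S$ is bounded. For the cross terms, note that $eS(\pi_\varphi(l_\psi)\eta)=el_\psi S(\eta)=0$ for $\eta\in H_\varphi$. By (a), $eS(H_\varphi)=0$. Thus $(be)^*S(\eta)=eS(\pi_\varphi(b^*)\eta)=0$, which proves (2).

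For a finite-rank operator $k=\sum_i\langle\,\cdot\,,\zeta_i'\rangle\zeta_i$ on $H$ and $z\in(\tilde A)_\omega$, put
$$J(k,z)=\sum_iS(\zeta_i)\,z\,S(\zeta_i')^*.$$
This does not depend on the expression for $k$, and $J(k,z)^*=J(k^*,z^*)$. By (2), the row $(S(\zeta_i))_i$ is a contraction when the $\zeta_i$ are orthonormal. The singular value decomposition of $k$ therefore gives $\|J(k,z)\|\le\|k\|\|z\|$. From (1) and (2),
$$[b,J(k,z)]=J([\pi(b),k],z),\qquad J(k,z)S(\zeta)=S(k\zeta)\,z\,e^2\tag{3}$$
for $b\in B$ and $\zeta\in H$.

**Lemma 3.2.** *Let $k=k^*$ have finite rank, with $\|[\pi(b),k]\|<\varepsilon$ for $b\in F$. Let $z$ be a self-adjoint contraction. Then $\exp(iJ(k,z))$ is $\varepsilon$-small.*

*Proof.* Let $\mathcal J$ be the set of $(a_n)\in A_\omega$ such that $\sigma(a_n)\to0$ strongly along $\omega$. It is a left ideal of $(\tilde A)_\omega$ and a right $\tilde A$-module. Since $el_\psi=0$ and $v^*l_\varphi=0$, (a) shows that $e,v^*\in\mathcal J$. Hence every $S(\zeta)^*$ lies in $\mathcal J$, and so does $J(k,z)$.

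Represent $J(k,z)$ by a bounded sequence of self-adjoint elements $a_n$. For $0\le\tau\le1$ and any vector $\xi$,
$$\|[\exp(i\tau a_n),b]\|\le\|[a_n,b]\|,\qquad\|\sigma(\exp(i\tau a_n))\xi-\xi\|\le\|\sigma(a_n)\xi\|.$$
By (3), $\lim_\omega\|[a_n,b]\|<\varepsilon$ for $b\in F$. Since $f$ is a coefficient of $\sigma$, the unitary $\exp(ia_n)$ is $\varepsilon$-small for $\omega$-almost all $n$. ∎

**Lemma 3.3.** *Given finitely many vectors $\eta_j\in H_\varphi$, there is an $\varepsilon$-small unitary $u\in(\tilde A)_\omega$ with $u^*S(\eta_j)d\in B_\omega$ for all $j$.*

*Proof.* By (F2), choose a finite-rank positive contraction $k_0$ on $H_\varphi$ that fixes the $\eta_j$ and almost commutes with $\pi_\varphi(F\cup F^*)$. By (F1), choose a unitary $Y:H_\psi\to H_\varphi$ that almost intertwines $\pi_\psi$ and $\pi_\varphi|_B$ on $F\cup F^*$.

Regard $T=k_0Y$ as an operator on $H$ vanishing on $H_\varphi$, and define $k=k^*$ by $ik=\frac\pi2(T-T^*)$. With sufficiently good choices, Lemma 3.2 shows that $u=\exp(iJ(k,1))$ is $\varepsilon$-small.

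Put $\zeta_j=Y^*\eta_j\in H_\psi$. The operator $T-T^*$ sends $\zeta_j$ to $\eta_j$ and $\eta_j$ to $-\zeta_j$, so $\exp(ik)\zeta_j=\eta_j$. By (3) and $ed=d$, we have $J(k,1)S(\zeta)d=S(k\zeta)d$ for all $\zeta$. Summing the exponential series gives $uS(\zeta_j)d=S(\eta_j)d$. Finally, $S(\zeta_j)d\in B_\omega$. ∎

### 3.3. Proof of Proposition 3.1

**(1)** The representation $\pi_\varphi$ is faithful on $\tilde A$. Choose unit vectors $(\eta_i),(\eta_j')\in H_\varphi^m$ such that
$$\lambda=\sum_{i,j}\langle\pi_\varphi(a_{ij})\eta_j',\eta_i\rangle$$
satisfies $|\lambda|>\|a\|-\delta$. Apply Lemma 3.3 to these $2m$ vectors to get $u=(u_n)$. Put $b_i=u^*S(\eta_i)d$ and $c_j=u^*S(\eta_j')d$. By (1) and (2), these form contractive columns over $B_\omega$, and
$$\sum_{i,j}b_i^*u^*a_{ij}uc_j=\lambda d^2.$$
The right side lies in $B_\omega$ and has norm $|\lambda|$. Lift the columns to contractive columns over $B$ and conjugate by $u_n$. This shows that $u_nBu_n^*$ satisfies $\mathrm N(a,\delta)$ for $\omega$-almost all $n$.

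**(2)** *Step 1: two vectors that detect $x$.* By Hahn–Banach, some norm-one functional on $A$ vanishes on $B$ and has modulus greater than $1$ at $x$. Write it as $\langle\rho(\cdot)\xi',\xi\rangle$, where $\rho$ is a representation on a separable Hilbert space and $\xi,\xi'$ are unit vectors.

The subspace $\overline{\rho(B)\xi'}$ reduces $\rho(B)$, contains $\xi'$, and is orthogonal to $\xi$. Apply (F2) in this subspace, and transport the result to $H_\varphi$ using (F1) for $A$. We obtain unit vectors $\eta,\eta'\in H_\varphi$ and a finite-rank positive contraction $k$ on $H_\varphi$ with
$$k\eta=0,\qquad k\eta'=\eta',\qquad\|[\pi_\varphi(b),k]\|<\varepsilon\quad(b\in F),$$
and such that $\lambda=\langle\pi_\varphi(x)\eta',\eta\rangle$ satisfies $|\lambda|>1$. Extend $k$ by zero on $H_\psi$.

By Lemma 3.3 there is an $\varepsilon$-small unitary $u=(u_n)$ such that the contractions
$$b=u^*S(\eta)d,\qquad c=u^*S(\eta')d$$
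lie in $B_\omega$.

*Step 2: storing $y$.* Apply Lemma 2.1 to $e_{4n}$, $u_n^*yu_n$ and $1/n$. This gives $h_n$ and $\Lambda_{j,n}$. Put $h=(h_n)$, and let $\Lambda_j$ act on $A_\omega$ coordinatewise by $(\Lambda_{j,n})_n$. Then
$$dh=hd=eh=h,\qquad\Lambda_1(h)\Lambda_2(h)\Lambda_3(h)=u^*yu.\tag{4}$$

*Step 3: the second rotation.* Put $U=\exp(iJ(k,h/10))$ and $V=Uu$. Then $V$ is $2\varepsilon$-small by Lemma 3.2, and $\|U-1\|\le1/10$. By (3) and (4),
$$Vb=S(\eta)d,\qquad Vc=S(\eta')\exp(ih/10)\,d.$$
Hence (1) and (2) give
$$b^*V^*xVc=\lambda\,d\exp(ih/10)\,d=\lambda\big(d^2+\exp(ih/10)-1\big).$$
Put $h'=-10i(\exp(ih/10)-1)$. The last identity says that
$$h'=10\,b^*(V^*xV)\frac{c}{i\lambda}+10i\,d^2.\tag{5}$$
Functional calculus gives $\|h'\|\le1$ and $\|h'-h\|\le1/20$. So the elements $m_j=\Lambda_j(h')$ are contractions, and by (4),
$$\|m_1m_2m_3-V^*yV\|\le\frac3{20}+\|y-U^*yU\|\le\frac3{20}+\frac2{10}<\frac12.$$

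Lift $b$ and $c/(i\lambda)$ to sequences of contractions in $B$, and lift $V$ to $2\varepsilon$-small unitaries $V_n$. By (5), $B$ satisfies $\mathrm G(V_n^*xV_n,V_n^*yV_n)$ for $\omega$-almost all $n$. Equivalently, $V_nBV_n^*$ satisfies $\mathrm G(x,y)$. ∎

## 4. Proofs of Theorem A and Corollary B

Whether $\operatorname{dist}(x,\iota(B))>1$ is known only once the limit $\iota$ has been constructed. The next lemma deals with this.

Let a topological group $G$ act continuously on a complete metric space $\mathcal X$. A *move in $\Omega\subset\mathcal X$ from $z$ to $z'$* is a continuous path $(g_\tau)_{0\le\tau\le1}$ in $G$ with $g_0=1$, $g_1z=z'$ and $g_\tau z\in\Omega$ for all $\tau$. Call an open set $O$ *accessible from $z$* if, for every neighbourhood $\Omega$ of $z$, there is a move in $\Omega$ from $z$ to a point of $O$.

**Lemma 4.1.** *Given $z_0\in\mathcal X$ and open sets $O_1,O_2,\dots$, there is a continuous path $(g_\tau)_{\tau\ge0}$ with $g_0=1$ such that $z=\lim_{\tau\to\infty}g_\tau z_0$ exists and lies in every $O_n$ that is accessible from $z$.*

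*Proof.* Put $\Omega_0=\mathcal X$. Suppose $z_{n-1}$ and an open set $\Omega_{n-1}\ni z_{n-1}$ have been chosen. If there is a move in $\Omega_{n-1}$ from $z_{n-1}$ into $O_n$, make it. Otherwise make the constant move. Call the endpoint $z_n$.

Choose an open $\Omega_n\ni z_n$ of diameter less than $1/n$ with $\overline{\Omega_n}\subset\Omega_{n-1}$. In the first case, also require $\Omega_n\subset O_n$. Concatenating the moves gives a path $(g_\tau)$ such that $g_\tau z_0$ converges to the unique point $z\in\bigcap_n\Omega_n$.

Suppose $O_n$ is accessible from $z$, and take a move in $\Omega_{n-1}$ from $z$ into $O_n$. By compactness of $[0,1]$, for large $m$ the same path is a move in $\Omega_{n-1}$ from $z_m$ into $O_n$. Precede it by the moves already made from $z_{n-1}$ to $z_m$, all of which lie in $\Omega_{n-1}$. This shows that the first case occurred at step $n$. Hence $z\in\Omega_n\subset O_n$. ∎

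### Proof of Theorem A

Let $\mathcal X$ be the set of pairs $(\iota,f)$, where $\iota:B\to A$ is a nondegenerate \*-homomorphism, $f\in A^*$, $\|f\|=1$ and $f\circ\iota=0$. Each such $\iota$ is injective because $B$ is simple, and is not surjective because $f\neq 0$.

Give $\mathcal X$ the point-norm topology in $\iota$ and the norm topology in $f$. Nondegeneracy is a $G_\delta$ condition: it says that for each $a$ in a countable dense set and each $n$, some $b\in B$ satisfies $\|\iota(b)a-a\|<1/n$. The other conditions are closed. So $\mathcal X$ is completely metrizable.

The unitary group of $\tilde A$, with the norm topology, acts continuously by
$$u\cdot(\iota,f)=(\operatorname{Ad}u\circ\iota,\ f\circ\operatorname{Ad}u^*).$$
Since $B\ne A$, the given inclusion is the first coordinate of some $z_0\in\mathcal X$.

Let $a$, $x$ and $y$ range over countable dense subsets of each $M_m(\tilde A)$, of $A$, and of the unit ball of $A$, respectively. Let $\delta$ range over the positive rationals. Each of the countably many conditions "$\iota(B)$ satisfies $\mathrm N(a,\delta)$" and "$\iota(B)$ satisfies $\mathrm G(x,y)$" defines an open subset of $\mathcal X$, because the same witnesses in $B$ work for all nearby $\iota$.

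Lemma 4.1 gives a path $(u_\tau)$ and a limit $(\iota,f)\in\mathcal X$. Put $B'=\iota(B)\subsetneq A$. Apply Proposition 3.1 to the inclusion $B'\subset A$ and the functional $f$. It shows that the set defined by $\mathrm N(a,\delta)$ is always accessible from $(\iota,f)$, and that the set defined by $\mathrm G(x,y)$ is accessible whenever $\operatorname{dist}(x,B')>1$. Hence $B'$ satisfies all of these conditions.

*Strong maximality.* Let $C\supsetneq B'$ be a closed subalgebra of $A$. Choose $x'\in C$ with $\operatorname{dist}(x',B')=2$. Choose $x$ in our dense set with $\|x-x'\|<10^{-3}$.

For each $y$ in our dense set, take witnesses for $\mathrm G(x,y)$. The elements $m_j'=10\Lambda_j(x')+b_j$ lie in $C$ and satisfy $\|m_j'-m_j\|<10^{-2}$. Therefore
$$\operatorname{dist}(y,C)\le\|m_1'm_2'm_3'-y\|<\tfrac12+3\cdot10^{-2}(2.01)^2<\tfrac34.$$
So every contraction in $A$ is within $3/4$ of the closed subspace $C$. By Riesz's lemma, $C=A$.

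*Essentiality.* Extend the inclusion $\widetilde{B'}\subset I(B')$ to a ucp map $\Phi:I(A)\to I(B')$. It is a $B'$-bimodule map. Witnesses for $\mathrm N(a,\delta)$ give
$$\|\Phi^{(m)}(a)\|\ge\|\Phi(b^*ac)\|>\|b_0\|-\delta>\|a\|-2\delta.$$
Thus $\Phi$ is completely isometric on $\tilde A$. By the essentiality of injective envelopes [Ham], it is completely isometric on $I(A)$. Its range is then an injective operator system containing $\widetilde{B'}$, so it equals $I(B')$. A unital surjective complete isometry between C\*-algebras is a \*-isomorphism. Hence $B'\subset A$ is essential, and $I(A)\cong I(B')$.

*The converse.* Let $0\ne B\subset A$ be strongly maximal, and let $K$ be a nonzero closed ideal of $B$. Let $R$ be the closed span of $KA$. Then
$$C=\{a\in A:aR\subset R\}$$
is a closed subalgebra containing $B$ and $R$. If $C=B$, then $B$ contains the closed span of $R^*R$, which is $A$ by simplicity. This is impossible, so $C=A$.

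Thus $R$ is a nonzero ideal of $A$, and $R=A$. Hence $K$ contains an approximate unit for $A$. It follows that $K=B$ and that the inclusion is nondegenerate.

If $B$ were elementary, the inclusion would be isomorphic to $B\otimes1\subset B\otimes A_0$ with $A_0$ unital, purely infinite and simple. A nontrivial projection $p\in A_0$ would then give the intermediate algebra $B\otimes C^*(1,p)$. ∎

### Proof of Corollary B

(1) By Kirchberg's embedding theorem [KP], $B$ embeds into $\mathcal O_2$, unitally if $B$ is unital. Let $A_0$ be the hereditary subalgebra generated by $B$. It is $\mathcal O_2$ in the unital case. Otherwise it is non-unital, hence isomorphic to $\mathcal O_2\otimes\mathbb K$ by Zhang's dichotomy [R1, §4.1] and Brown's stable isomorphism theorem. Apply Theorem A to the proper nondegenerate inclusion $B\otimes1\subset A_0\otimes\mathcal O_2\cong A_0$. The isomorphism of injective envelopes was obtained in its proof.

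(2) The conditions are clearly necessary. Conversely, every separable nuclear C\*-algebra is KK-equivalent to a Kirchberg algebra [R1, Prop. 8.4.5]. So there are a Kirchberg algebra $A_1$ and an invertible element of $KK(B,A_1)$.

By Kirchberg's existence theorem [G, Theorem A], every KK-class from a separable exact algebra to a Kirchberg algebra is induced by an injective \*-homomorphism. Let $A_0\subset A_1$ be the hereditary subalgebra generated by the resulting copy of $B$. It is full, so $B\subset A_0$ is a KK-equivalence. Apply Theorem A to the KK-equivalence $B\otimes1\subset A_0\otimes\mathcal O_\infty$. ∎

## 5. Proof of Theorem C

Now let $A$, $\Gamma$ and $\alpha$ be as in Theorem C, and let $s,t$ be two of the free generators. We use three more known facts.

**(F6)** (Cuntz [C].) If $p\ne1$ and $q\ne0$ are projections in $A$, then $upu^*\le q$ for some unitary $u\in A$.

**(F7)** (Kirchberg [KP, Prop. 1.7].) Every nuclear ucp map $A\to A$ is a point-norm limit of maps $a\mapsto V^*aV$ with $V\in A$ an isometry.

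**(F8)** ([S4, Prop. 3.4], which applies because free groups have the approximation property.) An element of $\mathcal D$ whose Fourier coefficients all lie in $1\otimes B$ belongs to $\mathcal C$.

We also use an elementary estimate. If $R_1,\dots,R_N$ are orthogonal projections and $\|z_i\|\le M$, then
$$\Big\|\frac1N\sum_iz_i\Big\|\le\max_i\|(1-R_i)z_i(1-R_i)\|+\frac{2M}{\sqrt N}.\tag{6}$$
To see this, write $z_i=(1-R_i)z_i(1-R_i)+R_iz_i+(1-R_i)z_iR_i$ and use orthogonality on the last two sums.

### 5.1. The perturbation

Choose mutually orthogonal nonzero projections $P_+,P_-,Q_+,Q_-\in A$. By (F6), after an inner perturbation we may assume
$$\alpha_s(1-P_-)\le P_+,\qquad\alpha_t(1-Q_-)\le Q_+.$$
Put $R=P_++P_-$ and $W=1-R$. For $m\ge1$ we have $\alpha_s^m(W)\le R$ and $\alpha_t^m(R)\le W$. So each of the families $(\alpha_s^m(W))_{m\in\mathbb Z}$ and $(\alpha_t^j(R))_{j\in\mathbb Z}$ is orthogonal. Consequently the projections
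$$W_{j,m}=\alpha_{t^js^m}(W)\le\alpha_t^j(R)\qquad(j\in\mathbb Z,\ m\ge1)$$
are mutually orthogonal.

Let $\mathcal N$ be the set of nuclear ucp maps $\Phi:A\to A$ with $\Phi(W)=1$. Choose a sequence $(\Phi_m)$ in $\mathcal N$ every tail of which is point-norm dense. Put $g_m=s^{-m}t^{m+1}s^m$.

**Lemma 5.1.** *There is an inner perturbation $\gamma$ of $\alpha$ with $\gamma_s=\alpha_s$ and $\gamma_t(R)\le W$, such that*
$$\|W(\gamma_{g_m}(a)-\Phi_m(a))W\|\to0\qquad(a\in A).$$

*Proof.* Apply (F7) to the maps $\alpha_{g_m}^{-1}\circ\Phi_m$. By separability, there are isometries $V_m$ with
$$\|\alpha_{g_m}(V_m^*aV_m)-\Phi_m(a)\|\to0\qquad(a\in A).\tag{7}$$
Since $\Phi_m(W)=1$, we can take $V_m^*WV_m$ as close to $1$ as we like. Replacing $V_m$ by $WV_m(V_m^*WV_m)^{-1/2}$, we may assume that $V_mV_m^*\le W$.

Put $w_m=W\alpha_{g_m}(V_m)^*$. Then $w_mw_m^*=W$, and $w_m^*w_m=\alpha_{g_m}(p_m)$ for a projection $p_m\le W$. The partial isometry $v_m=\alpha_{s^m}(w_m)$ satisfies
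$$v_mv_m^*=W_{0,m},\qquad v_m^*v_m=\alpha_{t^{m+1}s^m}(p_m)\le W_{m+1,m}.$$
For $1\le j\le m+1$, the skew-adjoint contraction
$$X_{j,m}=\alpha_t^{\,j-m-1}(v_m-v_m^*)$$
lies in the corner given by $W_{j,m}+W_{j-m-1,m}$. These corners are mutually orthogonal as $j$ and $m$ vary. Hence the series in
$$u=\exp\Big(\sum_{m\ge1}\frac\pi{2m}\sum_{j=2}^{m+1}X_{j,m}\Big)$$
converges in norm. Set $\gamma_t=\operatorname{Ad}u\circ\alpha_t$, and leave the other generators unchanged. Every term of the series is orthogonal to $\alpha_t(R)$. So $u$ acts as the identity on $\alpha_t(R)$, and $\gamma_t(R)=\alpha_t(R)\le W$.

Let $a\in p_mAp_m$. Since $\alpha_t(X_{j,m})=X_{j+1,m}$, induction on $j$ gives
$$\gamma_{t^js^m}(a)=\operatorname{Ad}\Big(\exp\frac{(j-1)\pi X_{j,m}}{2m}\Big)\big(\alpha_{t^js^m}(a)\big)\qquad(1\le j\le m+1).$$
Now $\exp(\frac\pi2X_{m+1,m})\,v_m^*v_m=v_m$. Taking $j=m+1$ and applying $\alpha_s^{-m}$, we get $\gamma_{g_m}(a)=w_m\alpha_{g_m}(a)w_m^*$. In particular $\gamma_{g_m}(p_m)=W$. So for every $a\in A$,
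$$W\gamma_{g_m}(a)W=\gamma_{g_m}(p_map_m)=W\alpha_{g_m}(V_m^*aV_m)W.$$
The lemma now follows from (7). ∎

Fix this $\gamma$, which does not depend on $B$ or $\beta$. The projections
$$R_i=\gamma_{s^it}(R)\le\alpha_s^i(W)\qquad(i\ge1)$$
are nonzero and mutually orthogonal.

### 5.2. Averaging

Let $E:\mathcal D\to A\otimes B$ be the canonical expectation, and let $u_g$ denote the canonical unitary multipliers.

**Lemma 5.2.** *Let $\Phi\in\mathcal N$, let $\psi$ be a pure state of $B$, and let $b_0\in B$ be a positive contraction. The map*
$$\mathcal D\to\mathcal D,\qquad x\mapsto\Phi\big((\mathrm{id}\otimes\psi)(E(x))\big)\otimes b_0,$$
*is a point-norm limit of $\mathcal C$-contractions.*

*Proof.* All the maps involved are contractive. So it suffices to approximate on finitely many elements $(a\otimes b)u_k$, with $a,b$ contractions and $k\in\Gamma$. Fix $\varepsilon>0$ and $N\geq 1$.

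For each $i\le N$, the map $\gamma_{s^it}^{-1}\circ\Phi$ lies in $\mathcal N$. By Lemma 5.1 there is $m=m(i)$, larger than the lengths of all the given $k$, such that $f_i=s^it\,g_m$ satisfies
$$\|(1-R_i)(\gamma_{f_i}(a)-\Phi(a))(1-R_i)\|<\varepsilon\tag{8}$$
for all the given $a$.

Excision [AAP] of the pure state $\psi\circ\beta_{f_i}^{-1}$ gives a positive norm-one $e_i\in B$ with $\|e_i\beta_{f_i}(b)e_i-\psi(b)e_i^2\|<\varepsilon/2$ for all the given $b$. Applying (F5) to $e_i^2$ and $b_0$, we get finitely many $d_{ij}\in e_iB$ with
$$\sum_jd_{ij}^*d_{ij}\le1,\qquad\Big\|\sum_jd_{ij}^*\beta_{f_i}(b)d_{ij}-\psi(b)b_0\Big\|<\varepsilon.\tag{9}$$
Define the $\mathcal C$-contraction
$$\Lambda(x)=\frac1N\sum_{i,j}d_{ij}^*u_{f_i}xu_{f_i}^*d_{ij}.$$
By (6), (8) and (9), $\Lambda(a\otimes b)$ is within $2\varepsilon+4/\sqrt N$ of $\Phi(a)\otimes\psi(b)b_0$.

Now let $k\ne1$. Then
$$\Lambda((a\otimes b)u_k)=\frac1N\sum_iz_iu_{f_ikf_i^{-1}}$$
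for contractions $z_i\in A\otimes B$. Since $m>|k|$, the reduced form of $s^mks^{-m}$ begins and ends with a nonzero power of $s$. So there is no further cancellation in
$$f_ikf_i^{-1}=s^it\,s^{-m}t^{m+1}\,(s^mks^{-m})\,t^{-m-1}s^m\,t^{-1}s^{-i}.$$
Let $D_i$ be the set of reduced words beginning with $s^it$. These sets are disjoint, and $f_ikf_i^{-1}(\Gamma\setminus D_i)\subset D_i$.

In the regular representation, the projections $1\otimes\chi_{D_i}$ commute with $A\otimes B$. Applying (6) with these projections gives $\|\Lambda((a\otimes b)u_k)\|\le2/\sqrt N$. As $\varepsilon$ and $N$ were arbitrary, the lemma follows. ∎

### 5.3. Conclusion

Let $X\subset\mathcal D$ be a closed $\mathcal C$-sub-bimodule not contained in $\mathcal C$. Since $B$ contains an approximate unit for $\mathcal D$, the space $X$ is invariant under left and right multiplication by every $u_g$. By (F8), some $x\in X$ has $E(x)\notin1\otimes B$.

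Slice maps by pure states of $B$ separate the points of $A\otimes B$. Hence there is a pure state $\psi$ of $B$ such that $a=(\mathrm{id}\otimes\psi)(E(x))$ is not a scalar. (Otherwise $E(x)=1\otimes(\varphi\otimes\mathrm{id})(E(x))$ for any state $\varphi$ of $A$.)

For some $i\le3$, the compression $(1-R_i)a(1-R_i)$ is not a multiple of $1-R_i$. Suppose all three were. The three scalars would agree, because any two of the projections $1-R_i$ dominate the remaining $R_l\ne0$. Any two of $R_1$, $R_2$, $R_3$ and $1-R_1-R_2-R_3$ lie under a common $1-R_i$, so $a$ would be a scalar.

Replacing $x$ by $u_{s^it}^*xu_{s^it}$ and $\psi$ by $\psi\circ\beta_{s^it}$, we may therefore assume that $WaW\notin\mathbb CW$. Choose states $\varphi_1,\varphi_2$ of $A$ with $\varphi_1(W)=\varphi_2(W)=1$ and $\varphi_1(a)\ne\varphi_2(a)$. Put
$$\ell=((\varphi_1-\varphi_2)\otimes\psi)\circ E,$$
and rescale $x$ so that $\ell(x)=1$.

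Let $y\in A$ and $b\in B$ be positive contractions. Both $\varphi_1(\cdot)y+\varphi_2(\cdot)(1-y)$ and $\varphi_2(\cdot)1$ lie in $\mathcal N$. Subtracting the corresponding maps of Lemma 5.2 shows that
$$T_{y,b}(z)=\ell(z)\,y\otimes b$$
is a point-norm limit of differences of $\mathcal C$-contractions. Hence $y\otimes b=T_{y,b}(x)\in X$. Thus $A\otimes B\subset X$, and so $X=\mathcal D$. This proves (1).

For (2), take $\ell$ and $x$ as above for $X=\mathcal D$. A bounded $\mathcal C$-bimodule map $\Theta$ commutes with all $\mathcal C$-contractions, and hence with every $T_{y,b}$. Evaluating at $x$ gives
$$\Theta(y\otimes b)=\ell(\Theta(x))\,y\otimes b.$$
Since $(A\otimes B)\mathcal C$ spans a dense subspace of $\mathcal D$, we get $\Theta=\ell(\Theta(x))\,\mathrm{id}$.

Finally, a completely positive map on $\mathcal D$ fixing $\mathcal C$ is contractive, because $\mathcal C$ contains an approximate unit. It has $\mathcal C$ in its multiplicative domain, so it is a $\mathcal C$-bimodule map. By (2) it is the identity. ∎
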